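\documentclass{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{clm}[thm]{Claim}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\co}{\operatorname{co}}
\newcommand{\Def}{\mathcal{D}}
\newcommand{\ma}{\mathbf{a}}
\newcommand{\mb}{\mathbf{b}}
\newcommand{\eps}{\varepsilon}

\title{Sharp stability of the Brunn--Minkowski inequality\\ in the full range of parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $A,B\subset\R^n$ have volume one, let $t\in(0,1/2]$, and write $|tA+(1-t)B|=1+\delta$. Figalli, van Hintum and Tiba proved sharp stability estimates for $\delta$ sufficiently small in terms of $n$ and $t$. We obtain the sharp estimates for all $t$ and $\delta$, up to dimensional constants. After a translation, $|A\triangle B|=O_n(\sqrt{\delta/t})$ always holds. In the whole range $\delta<t^n$ in which any bound is possible, $A$ and $B$ lie in a convex set of volume $1+O_n(\sqrt{\delta/t}+t^{1-n}\delta)$. In the same range $|\co(A)\setminus A|=O_n(t^{-1}\delta)$ and $|\co(B)\setminus B|=O_n(t^{1-n}\delta)$, which proves a conjecture of those authors.
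\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $A,B\subset\R^n$ be measurable sets of the same finite positive volume and let $t\in(0,1/2]$. By the Brunn--Minkowski inequality, the \emph{deficit}
$$\delta=\delta_t(A,B):=\frac{|tA+(1-t)B|}{|A|}-1$$
is nonnegative, where $|\cdot|$ is outer Lebesgue measure. It vanishes only when $A$ and $B$ are translates of one convex set with null sets removed. The stability problem asks how far from this configuration the sets can be, for given $t$ and $\delta$. Since $t$ encodes the ratio of the sizes of two summands, the dependence on $t$ is an essential part of the question. The limit $t\to0$ is the anisotropic isoperimetric inequality.

On the line the answer comes from Freiman's $3k-4$ theorem. In higher dimensions, Christ \cite{Chr} proved qualitative stability, and Figalli and Jerison \cite{FJ} gave the first quantitative estimate. Figalli, van Hintum and Tiba \cite{FHT} then showed that there is $d_{n,t}>0$ such that for $\delta<d_{n,t}$, up to translation,
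\begin{align}
|\co(A\cup B)\setminus A|&\le C_n\,t^{-1/2}\delta^{1/2}|A|,\label{eq:FHT1}\\
|\co(A)\setminus A|+|\co(B)\setminus B|&\le t^{-Cn^8}\delta|A|.\label{eq:FHT2}
\end{align}
They proposed the following optimal form of \eqref{eq:FHT2}.

\begin{conj}[{\cite[Conjecture 14.1]{FHT}}]\label{conj}
If $\delta$ is small enough in terms of $n$ and $t$, then $|\co(A)\setminus A|\le C_nt^{-1}\delta|A|$ and $|\co(B)\setminus B|\le C_nt^{1-n}\delta|A|$.
\end{conj}

The planar cases of \eqref{eq:FHT1} and of Conjecture \ref{conj} are due to van Hintum, Spink and Tiba \cite{HSTplanar}, who also proved linear estimates for $A=B$ \cite{HSThom} and for hypographs \cite{HSTsup}. Van Hintum and Keevash \cite{HK} showed that the convex hulls have bounded volume when $\delta<t^n$, and that this threshold is exact.

The estimate $|A\triangle B|\le C_n\sqrt{\delta/t}\,|A|$, with no restriction on $\delta$, was known under convexity assumptions. It was proved by Figalli, Maggi and Pratelli \cite{FMP09,FMP10} for two convex sets, by Figalli, Maggi and Mooney \cite{FMM} when one set is a ball, and by Barchiesi and Julin \cite{BJ} when one set is convex. After \cite{FHT}, a second proof of square-root stability appeared in \cite{FHT24} and a functional version in \cite{FHT25}. For general sets the constants in both depend on $t$.

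We determine the order of all these distances for all $t$ and $\delta$. In the following four theorems $n\ge2$, $t\in(0,1/2]$, the sets $A,B\subset\R^n$ are measurable with equal finite positive volume, and $\delta=\delta_t(A,B)$. The constants $C_n,c_n>0$ depend on $n$ alone.

\begin{thm}\label{thm:main}
If $\delta<t^n$, then, up to translation, there is a convex set $K\supset A\cup B$ with
$$|K\setminus A|+|K\setminus B|\le C_n\big(t^{-1/2}\delta^{1/2}+t^{1-n}\delta\big)|A|.$$
\end{thm}

In particular, \eqref{eq:FHT1} holds with $d_{n,t}=t^{\max\{n,2n-3\}}$. Both terms in Theorem \ref{thm:main} are needed, so this exponent cannot be lowered. The next theorem proves Conjecture \ref{conj} in the largest possible range.

\begin{thm}\label{thm:linear}
If $\delta<t^n$, then
$$|\co(A)\setminus A|\le C_nt^{-1}\delta|A|\qquad\text{and}\qquad|\co(B)\setminus B|\le C_nt^{1-n}\delta|A|.$$
\end{thm}

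The symmetric difference requires no hypothesis at all.

\begin{thm}\label{thm:sym}
Up to translation, $|A\triangle B|\le C_nt^{-1/2}\delta^{1/2}|A|$.
\end{thm}

After rescaling, this gives for all measurable $X,Y$ of finite positive volume
$$|X+Y|^{1/n}-|X|^{1/n}-|Y|^{1/n}\ge c_n\min\{|X|,|Y|\}^{1/n}\,\alpha(X,Y)^2,$$
where $\alpha(X,Y)$ is the least measure of the symmetric difference of homothetic copies of $X$ and $Y$ of volume one. This is the inequality of \cite{FMP09,FMP10,BJ} without any convexity assumption.

Finally, the hull of the set with the smaller weight is controlled far beyond $\delta=t^n$.

\begin{thm}\label{thm:light}
If $\delta\le c_nt^{n/(n+1)}$, then $|\co(A)\setminus A|\le C_n\big(\delta/t+(\delta/t)^n\big)|A|$.
\end{thm}

\subsection{Sharpness}

The following examples show that the bounds and the ranges are optimal, apart from the values of $C_n$ and $c_n$. The first three appear in \cite{FHT}. Let $I=[0,1]^n$ and $p=(\frac12,\dots,\frac12,1+h)$, where $h>0$.
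\begin{enumerate}
\item Let $A=[0,1+h]\times[0,1]^{n-1}$ with $h\le2$, and let $B$ be obtained by exchanging the first two coordinates. Then $\delta=t(1-t)h^2/(1+h)$, and $|A\triangle(B+x)|\ge2h$ for all $x$.
\item Let $A=I$ and $B=I\cup\{p\}$. Then $\delta=t^{n-1}\min\{(1-t)h,t\}$ and $|\co(B)\setminus B|=h/n$. So the term $t^{1-n}\delta$ is needed for every $\delta<t^n$, and no bound holds at $\delta=t^n$.
\item Let $A=I\cup\{p\}$ and $B=I$. Then $\delta\le th$ and $|\co(A)\setminus A|=h/n$.
\item Let $A=I\cup\{0,L\}^n$ and $B=I$, with $2\le L\le1/t$. Then $\delta\le C_ntL$ and $|\co(A)|=L^n$.
\item Let $s=t/(1-t)$ and $N=\lceil s^{-n/(n+1)}\rceil$. For a long vector $w$, let $A=2^{-1/n}I+\{0,w\}$ and $B=N^{-1/n}I+\{0,sw,\dots,(N-1)sw\}$. Then $1+\delta\le(1+1/N)(1+sN^{1/n})^n\le1+C_nt^{n/(n+1)}$, while $|\co(A)|\to\infty$ as $|w|\to\infty$.
\end{enumerate}

\subsection{Notation and conventions}

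The letters $C$ and $c$ denote large and small positive constants that may change from line to line. They depend on $n$ and on auxiliary parameters fixed in the statement at hand, but never on the sets or on $t$. We write $\BB(x,r)$ for a closed ball, $\BB_r=\BB(0,r)$, and $X[k]=X+\dots+X$ for the sum of $k$ copies of $X$. For subsets of a line or a hyperplane, $|\cdot|$ is the measure of the corresponding dimension.

\subsection{Overview of the proofs of the main results}

We first bound $|\co(A)\setminus A|$. If $\co(A)$ is a simplex, we use the stopping-time subdivision of \cite{FHT}. It reduces the problem to simplices in which a fixed proportion of the volume is missing. On these the deficit is at least $ct$, by an application of Pl\"unnecke's inequality in the manner of Ruzsa \cite{Ruz}. To pass to general hulls, we observe that the deficit is superadditive over every regular triangulation, because $B$ can be cut by a matching power diagram \cite{AHA}. This step loses nothing, however many vertices there are.

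For Theorem \ref{thm:sym} we use the Brenier map, as do \cite{FMP09,FMP10,FHT24}. We parametrise it by the points of the sumset. In this variable the displacement is $O(1/t)$-Lipschitz, so the part of the sumset missed by the transport contributes only $O(\delta/t)$ to its total variation. A trace estimate along lines concludes.

For $|\co(B)\setminus B|$ we localise to tubes over simplices, following \cite[Section 10]{FHT}. The hypothesis $\delta<t^n$ forces $B$ to have positive density around each of its points at all scales above $Ct$, and this gives a pointwise inequality between the heights of fibres. We iterate that inequality along chains running from the vertices of a face of the hull towards a point of the face. With barycentric weights, the terms coming from $A$ have a favourable sign by concavity.

\subsection{Structure of the paper}

Section \ref{sec:red} contains qualitative estimates that are uniform in $t$. Sections \ref{sec:A}, \ref{sec:sym} and \ref{sec:B} carry out the three steps above, and Section \ref{sec:end} completes the proofs. We do not use \eqref{eq:FHT1} or \eqref{eq:FHT2}. Two steps rely on compactness, so we do not claim that our constants are computable, as those of \cite{FHT} are.

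\section{Initial reductions}\label{sec:red}

\subsection{Setup}

We use three earlier stability results.

\begin{thm}[\cite{FJ}]\label{thm:FJ}
For $\tau,\eta>0$ there is $c>0$ such that if $t\in[\tau,1-\tau]$ and $\delta_t(A,B)\le c$, then, up to translation, $|\co(A\cup B)|\le(1+\eta)|A|$.
\end{thm}

\begin{thm}[\cite{HK}; see also {\cite[Proposition 8.3]{FHT}}]\label{thm:HK}
For $\tau>0$ there is $C$ such that if $t\in[\tau,1/2]$ and $\delta_t(A,B)<t^n$, then $|\co(A)|+|\co(B)|\le C|A|$.
\end{thm}

\begin{thm}[{\cite[Theorem 2]{BJ}}]\label{thm:BJ}
If $K$ is a convex body, $|X|=|K|$ and $r>0$, then
$$|X+rK|-(1+r)^n|K|\ge c\,r\,\inf_x|X\triangle(K+x)|^2/|K|.$$
\end{thm}

It suffices to prove Theorems \ref{thm:linear}--\ref{thm:light} for compact sets. Indeed, choose compact $A_j\subset A$ and $B_j\subset B$ of measure $(1-1/j)|A|$ that contain the first $j$ terms of dense sequences in $A$ and $B$. Then $\limsup\delta_t(A_j,B_j)\le\delta$, and the volumes of the convex hulls converge. Also, the infimum of $|A\triangle(B+x)|$ is attained, since $x\mapsto|A\cap(B+x)|$ is continuous and vanishes at infinity.

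Until the end of Section \ref{sec:B}, the sets $A$ and $B$ are therefore compact. For a parameter $s>0$ we write
$$V=|A|=|B|,\qquad P=\co(A),\qquad D=B+sA,\qquad\Phi(m)=(m^{1/n}+sV^{1/n})^n,$$
and $\Delta$ denotes any \emph{positive} number with
$$|D|\le(1+s)^nV+\Delta=\Phi(V)+\Delta.$$
If $s=t/(1-t)$, then $|D|-\Phi(V)=(1+s)^n\delta V$. In particular, $\delta<t^n$ means that we can take $\Delta<s^nV$. The Brunn--Minkowski inequality reads $|X+sA|\ge\Phi(|X|)$ for nonempty compact $X$. Note that $\Phi'\ge1$, and that $\Phi'\le(1+2s)^n$ on $[V/2,\infty)$.

\begin{defn}
For $0<\eta\le\frac12\min\{1,|\BB_1|\}$, the pair $(A,B)$ is \emph{$\eta$-normalised} if $\BB_1\subset P\subset\BB_n$ and $|P\setminus A|+|P\triangle B|\le\eta$.
\end{defn}

For such a pair $c\le V\le C$. We may always translate $A$ and $B$ separately, and apply an invertible linear map to both, rescaling $\Delta$ together with $V$.

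\subsection{Propositions}

\begin{prop}\label{prop:hull}
There are $c,C$ such that if $s\le c$ and $|D|\le(1+s)^n(1+\delta)V$ with $0\le\delta\le cs^{n/(n+1)}$, then $|P|\le C\max\{1,\delta/s\}^nV$.
\end{prop}

\begin{prop}\label{prop:norm}
For $\eta>0$ small and $\Lambda\ge1$ there are $c,C$ such that if $s\le\Lambda$ and $\Delta\le csV$, then, after translations and a linear map, $(A,B)$ is $\eta$-normalised and $|B\setminus(1+\eta)P|\le C\Delta/s$.
\end{prop}

\subsection{Auxiliary Lemmas}

\begin{lem}\label{lem:plu}
For $k\ge1$ and $\gamma>0$ there is a compact set $X$ with $|X|>0$, $|X\setminus B|\le\gamma$ and $|X+sA[k]|\le(|D|/V+\gamma)^k|X|$.
\end{lem}

\begin{lem}\label{lem:torus}
Let $V=1$. Then $|A[2k]|\ge ck^n\min\{k,|P|\}$ for all $k\ge1$. Moreover, there is $m\le C|P|$ such that $A[m+k]$ contains a translate of $kP$ for all $k\ge1$.
\end{lem}

\begin{lem}\label{lem:seq}
Let $\sigma>0$, $L\ge0$ and $0<\mu_0\le\dots\le\mu_N$, with $L\mu_N\le1/4$. If
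$$(\mu_k+\sigma)^n\le(1+L\sigma)^n\mu_{k+1}^n+\tfrac12\sigma\mu_0^{n-1}\qquad(0\le k<N),$$
then $\mu_N\ge N\sigma/4$.
\end{lem}

\begin{lem}\label{lem:growth}
Let $s\le1$ and let $(A,B)$ be $\eta$-normalised for some $\eta$.
\begin{enumerate}[(a)]
\item If $X,X'\subset B$ are nonempty compact sets at distance more than $2ns$, and $|X'|\ge V/2$, then
$$\Phi(|X|)\le|X+sA|\le\Delta+(1+2s)^n|B\setminus X'|.$$
\item There are $C_0,c>0$, depending only on $n$, such that if $Y$ is closed and $|B\cap Y|^{1-1/n}\ge C_0\Delta/s$, then $|B\cap(Y+\BB_r)|\ge cr^n$ for $3ns\le r\le1$.
\end{enumerate}
\end{lem}

\subsection{Proofs of Propositions}

\begin{proof}[Proof of Proposition \ref{prop:hull}]
Assume $V=1$. Let $\rho=\max\{s,\delta\}$ and $k=\lceil1/\rho\rceil$. Lemma \ref{lem:plu} with $\gamma=\rho$ gives $s^n|A[2k]|\le2(1+C\rho)^{2k}\le C$. By Lemma \ref{lem:torus}, $\min\{k,|P|\}\le C_1(\rho/s)^n$ for some $C_1=C_1(n)$. If $c$ is small, then $C_1\rho^{n+1}<s^n$, so $k>C_1(\rho/s)^n$. Hence the minimum is $|P|$.
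\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:norm}]
Let $\theta$ be small in terms of $n$ and $\eta$. If $s\ge\theta^2$, apply Theorem \ref{thm:FJ} and put $P$ in John's position. A convex set containing $P$ whose volume is close enough to $|P|$ lies in $(1+\eta)P$, so both conclusions follow.

Now let $s<\theta^2$, $V=1$ and $\Delta\le\theta s$. By Proposition \ref{prop:hull} we have $|P|\le C$, so $m\le C$ in Lemma \ref{lem:torus}. Apply Lemma \ref{lem:plu} with $k=m+\lceil\theta/s\rceil$ and $\gamma=\theta s$. Since $sA[k]$ contains a translate of $\theta P$ and $ks\le\theta+C\theta^2$,
$$|X+\theta P|\le e^{(n+2\theta)ks}|X|\le(1+n\theta+C\theta^2)|X|.$$
The left side is at least $(1+r)^n|X|$, where $r=\theta(|P|/|X|)^{1/n}$. Thus $|P|\le(1+C\theta)|X|$. As $|X|\le1+\gamma$ and $|P|\ge1$, we get $|P\setminus A|+|X\triangle B|\le C\theta$ and $|r-\theta|\le C\theta^2$. Apply Theorem \ref{thm:BJ} to the dilate of $P$ of volume $|X|$. It gives $|X\triangle(P+x)|\le C\sqrt\theta$ for some $x$. After translating $B$ and putting $P$ in John's position, the pair is $C\sqrt\theta$-normalised.

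Let $Y$ be the closure of $\R^n\setminus(1+\eta)P$. The set $Y+\BB_\eta$ misses the interior of $P$, so $|B\cap(Y+\BB_\eta)|\le C\sqrt\theta$. For $\theta$ small, Lemma \ref{lem:growth}(b) therefore forces $|B\cap Y|\le(C_0\Delta/s)^{n/(n-1)}\le C\Delta/s$.
\end{proof}

\subsection{Proofs of Auxiliary Lemmas}

\begin{proof}[Proof of Lemma \ref{lem:plu}]
Pl\"unnecke's inequality \cite[Section 6.5]{TV} states that if finite nonempty sets $\mathcal A,\mathcal B$ in an abelian group satisfy $\#(\mathcal B+\mathcal A)\le M\#\mathcal B$, then some nonempty $\mathcal X\subset\mathcal B$ satisfies $\#(\mathcal X+\mathcal A[k])\le M^k\#\mathcal X$.

Let $I_\xi=[0,\xi]^n$. Let $\mathcal B$ be the set of $p\in\xi\mathbb Z^n$ for which $p+I_\xi$ meets $B$, and let $\mathcal A$ be the set of all vertices of the grid cubes that meet $sA$. For small $\xi$, compactness allows us to take $M=|D|/V+\gamma$, and gives $|(\mathcal B+I_\xi)\setminus B|\le\gamma$. Put $X=\mathcal X+I_\xi$. Since $sA+I_\xi\subset\mathcal A+I_\xi$, induction gives $X+sA[k]\subset\mathcal X+\mathcal A[k]+I_\xi$.
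\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:torus}]
Let $S$ be a simplex of largest volume with vertices in $A$. Translate so that its vertices are $0,w_1,\dots,w_n$. By maximality, $P\subset\Pi:=\sum_i[-1,1]w_i$. Let $\Gamma$ be the lattice generated by the $w_i$, and let $\pi$ be the projection onto $\R^n/\Gamma$. Then $2^{-n}|P|\le\det\Gamma\le n!|P|$ and $|\pi(A)|\ge2^{-n}$. Macbeath's inequality \cite{Mac} states that $|U+U'|\ge\min\{|U|+|U'|,\det\Gamma\}$ for nonempty compact subsets of the torus. Hence
$$|\pi(A[k])|\ge\min\{2^{-n}k,\det\Gamma\}.$$
The set $A[k]$ contains the $\binom{k+n}n$ points of $\Gamma\cap kS$. So $A[2k]$ has at least this many points above each point of $\pi(A[k])$, which proves the first assertion.

For $j=\lceil2^n\det\Gamma\rceil$, the closed set $\pi(A[j])$ has full measure, so it is the whole torus. Let $l=2n(n+j)$. Then $lS$ contains a translate $x+(n+j)\Pi$. Every $z\in x+nP$ can be written as $z=w+\gamma$ with $w\in A[j]\subset j\Pi$ and $\gamma\in\Gamma$, and then $\gamma\in\Gamma\cap lS\subset A[l]$. Thus $A[m]\supset x+nP$ for $m=j+l$. Finally $A+nP=(n+1)P$, because a convex combination of $n+1$ points has a coefficient of size at least $1/(n+1)$. By induction, $A[m+k]\supset x+(n+k)P$.
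\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:seq}]
We have $(\mu_k+\sigma)^n-\frac12\sigma\mu_0^{n-1}\ge(\mu_k+\sigma/2)^n$. Hence $\mu_k+\sigma/2\le(1+L\sigma)\mu_{k+1}\le\mu_{k+1}+\sigma/4$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:growth}]
In (a), the sets $X+sA$ and $X'+sA$ are disjoint, so $|X+sA|\le\Delta+\Phi(V)-\Phi(|X'|)$.

For (b), put $\sigma=sV^{1/n}$, $L=2V^{-1/n}$, $N=\lfloor r/(3ns)\rfloor$, $Y_k=Y+\BB_{3nsk}$ and $\mu_k=|B\cap Y_k|^{1/n}$. If $L\mu_N>1/4$, we are done. Otherwise $\mu_N^n\le V/2$, and (a) applies to $B\cap Y_k$ and the closure of $B\setminus Y_{k+1}$. It gives $(\mu_k+\sigma)^n\le\Delta+(1+L\sigma)^n\mu_{k+1}^n$. For $C_0$ large we have $\Delta\le\frac12\sigma\mu_0^{n-1}$, and Lemma \ref{lem:seq} gives $\mu_N\ge cr$.
\end{proof}

\section{Intermediate results for the Linear Theorem (Theorem \ref{thm:linear}): the set $A$}\label{sec:A}

\subsection{Setup}

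For a compact set $X$ of positive measure, let
$$\Def(X)=\inf\big\{|Y+sX|-(1+s)^n|X|\ :\ Y\text{ compact},\ |Y|=|X|\big\}\ge0.$$
Put $\Def(X)=0$ if $|X|=0$. Note that $\Def(A)\le\Delta$.

\begin{defn}
For a compact set $E$, an \emph{$E$-simplex} is a closed $n$-simplex $S$ with vertices in $E$. Its \emph{vacancy} is $|S\setminus E|/|S|$. To \emph{split} $S$ at an interior point $p$ is to replace it by the $n+1$ simplices obtained by substituting $p$ for one vertex.
\end{defn}

\subsection{Proposition}

\begin{prop}\label{prop:A}
For $\Lambda\ge1$ there are $c,C$ such that if $s\le\Lambda$ and $\Delta\le csV$, then $|P\setminus A|\le C\Delta/s$.
\end{prop}

\subsection{Auxiliary Lemmas}

\begin{lem}\label{lem:super}
Let $\phi(x)=\max_i(p_i\cdot x-q_i)$, with finitely many distinct $p_i$. Let $R_i$ be the closed set on which the $i$th term is maximal. Then $\Def(X)\ge\sum_i\Def(X\cap R_i)$ for all compact $X$. In particular, $\Def(X)\ge\Def(X\cap R)$ for every convex polytope $R$.
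\end{lem}

The next lemma is the stopping-time argument of \cite[Section 8 and Lemma 10.7]{FHT}. We include a proof for general compact sets.

\begin{lem}\label{lem:stop}
Let $0<\alpha\le2^{-n-2}/(n+1)$, and let $S$ be an $E$-simplex of vacancy at most $\alpha$. By repeated splitting one obtains countably many $E$-simplices in $S$, with disjoint interiors and vacancies in $(\alpha,(2n+2)\alpha]$, which cover almost all of $S\setminus E$.
\end{lem}

\subsection{Proof of Proposition \ref{prop:A}}

\begin{proof}
Let $\alpha=2^{-n-2}/(n+1)$. Consider an $A$-simplex $S'$ of vacancy in $(\alpha,1/2]$. Since $\co(A\cap S')=S'$, Proposition \ref{prop:norm} applied to $A\cap S'$ shows that $\Def(A\cap S')\ge cs|A\cap S'|\ge cs|S'\setminus A|$. The pieces obtained by splitting a simplex at $p$ are cut out by the domains of linearity of its gauge function centred at $p$. Lemmas \ref{lem:super} and \ref{lem:stop} therefore give
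\begin{equation}\label{eq:simplex}
|S\setminus A|\le Cs^{-1}\Def(A\cap S)\quad\text{for every $A$-simplex $S$ of vacancy at most $\alpha$.}
\end{equation}

By Proposition \ref{prop:norm} and a further translation, we may assume that $0\in A$, that $\BB_{1/2}\subset P\subset\BB_{2n}$, and that $|P\setminus A|$ is as small as we wish. Define $\lambda$ by $\lambda^n=1-\alpha/2$. We first show that
\begin{equation}\label{eq:interior}
|\lambda P\setminus A|\le C\Delta/s.
\end{equation}
Let $\rho=(1-\lambda)/4$, so that $\lambda P+\BB_{2\rho}\subset P$. Cover $\lambda P$ by at most $C$ balls of radius $\rho/(4n)$ centred in $\lambda P$. Around each centre take a regular simplex of circumradius $\rho$, and move each vertex by at most $\rho/(4n)$ to a point of $A$. The new simplex contains the ball, and its vacancy is at most $\alpha$. So \eqref{eq:interior} follows from \eqref{eq:simplex} and $\Def(A\cap S)\le\Def(A)$.

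Let $P'$ be a polytope with vertices in $A$ and with $0$ in its interior. Lift $0$ to height $0$, and lift the vertices of $P'$ to generic heights close to $1$. The lower convex hull of the lifted points is the graph of a convex piecewise affine function on $P'$. Its domains of linearity form a triangulation $\mathcal T$ that refines the subdivision into cones over the facets. Thus each $S\in\mathcal T$ is an $A$-simplex with $0$ as a vertex, and by Lemma \ref{lem:super},
$$\sum_{S\in\mathcal T}\Def(A\cap S)\le\Def(A\cap P')\le\Delta.$$
By \eqref{eq:simplex}, the simplices of vacancy at most $\alpha$ contribute at most $C\Delta/s$ to $|P'\setminus A|$. For any other $S\in\mathcal T$,
$$|\lambda S\setminus A|\ge|S\setminus A|-\tfrac\alpha2|S|\ge\tfrac12|S\setminus A|.$$
So these contribute at most $2|\lambda P\setminus A|\le C\Delta/s$. Let $|P\setminus P'|\to0$ to finish.
\end{proof}

\subsection{Proofs of Auxiliary Lemmas}

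\begin{proof}[Proof of Lemma \ref{lem:super}]
Assume $|X|>0$, put $X_i=X\cap R_i$, and discard the indices with $|X_i|=0$. Let $Y$ be compact with $|Y|=|X|$. As in \cite{AHA}, consider the convex function
$$(r_i)_i\longmapsto\int_Y\max_i(p_i\cdot y-r_i)\,dy+\sum_i|X_i|r_i.$$
It is unchanged by adding a constant to all the $r_i$, and it is coercive on $\{\min r_i=0\}$. So it has a minimiser. Its $i$th partial derivative is $|X_i|-|Y_i|$, where $Y_i$ is the part of $Y$ on which the $i$th term is maximal. Thus $|Y_i|=|X_i|$ at the minimiser.

On $Y_i+sX_i$, the index $i$ maximises $p_i\cdot z-r_i-sq_i$. These sumsets therefore overlap in null sets, and
$$|Y+sX|-(1+s)^n|X|\ge\sum_i\big(|Y_i+sX_i|-(1+s)^n|X_i|\big)\ge\sum_i\Def(X_i).$$
For the last assertion, let $\phi$ be the maximum of $0$ and the affine functions defining $R$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:stop}]
Let $\beta=1/(2n+2)$. The points of a simplex with all barycentric coordinates at least $\beta$ make up a proportion $2^{-n}$ of it. If the vacancy is at most $\alpha$, one of them lies in $E$, and we split there. Each piece has relative volume at least $\beta$, and so has vacancy at most $\alpha/\beta$. We stop at the pieces of vacancy greater than $\alpha$ and continue with the others.

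The distance from the splitting point to each vertex is at most $1-\beta$ times the diameter. So replacing the $n+1$ vertices one after another multiplies the diameter by at most $1-\beta$. Given $\rho>0$, there is thus an $N$ with the following property: within $N$ generations, every unstopped simplex has a descendant of relative volume at least $\beta^N$ that is stopped or has diameter less than $\rho$. Hence the unstopped simplices of generation $jN$ and diameter at least $\rho$ have total volume at most $(1-\beta^N)^j|S|$. A point at distance more than $\rho$ from $E$ lies in no $E$-simplex of diameter less than $\rho$. So almost every such point lies in a stopped simplex. Let $\rho\to0$.
\end{proof}

\section{Proof of the Quadratic Theorem (Theorem \ref{thm:sym})}\label{sec:sym}

\subsection{Proposition}

\begin{prop}\label{prop:OT}
For $\eps\in(0,1/20]$ there are $\eta,C>0$ with the following property. Let $s\le1$, let $(A,B)$ be $\eta$-normalised, and let $\Delta\le\eta s$. Put
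$$B'=\{y\in B:y+s(1-\eps)P\subset D\}.$$
There are a Borel set $G\subset D$ and Lipschitz maps $\ma,\mb\colon\R^n\to\R^n$ with $\mb(z)+s\ma(z)=z$ such that, writing $v=\mb-\ma$:
\begin{enumerate}[(a)]
\item $\ma(G)\subset A$, the set $\mb(G)$ is a subset of $B'$ of full measure, and $\mb$ is $1$-Lipschitz;
\item $|B\setminus B'|+|D\setminus G|\le C\Delta$, and $|F|\le2^n|\ma(F)|+C\Delta$ for all Borel $F\subset G$;
\item $v$ is $s^{-1}$-Lipschitz and $\int_D\|\nabla v\|\le C\sqrt{\Delta/s}$;
\item $|v|\le\eps$ on $Z:=(1+\eta)(1+s)P$.
\end{enumerate}
\end{prop}

\subsection{Proof of Theorem \ref{thm:sym}}

\begin{proof}
Let $s=t/(1-t)$. The theorem is trivial if $\delta\ge ct$. So we may apply Propositions \ref{prop:norm}, \ref{prop:A} and \ref{prop:OT}, with $\eps=1/20$ and the corresponding $\eta$. Let $\beta=\sqrt{\Delta/s}\le1$. Since $|P\setminus A|\le C\beta^2$ and $|A|=|B|$, it suffices to find $w$ with $|B\setminus(P+w)|\le C\beta$.

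Set $\|\nabla v\|=1/s$ where $v$ is not differentiable. For a line $\ell$ and a unit vector $u$, put
$$I(\ell)=\int_{\ell\cap D}\|\nabla v\|,\qquad m_u(x)=|(x+\R u)\cap(P\setminus A)|.$$
Call $\ell$ \emph{good} if $|\ell\cap(D\setminus G)|<t/32$. Let $G_0=G\cap\BB_{1/8}$. If $z\in G$ and $|\mb(z)|\le1/40$, then $z\in Z$, and so $z=(1+s)\mb(z)-sv(z)\in\BB_{1/8}$. By (a), $|G_0|\ge|B'\cap\BB_{1/40}|\ge c$.

\begin{clm}\label{clm:line}
If $z_0\in G_0$, the line $\ell=z_0+\R u$ is good, and $z\in G\cap Z\cap(z_0+\R_+u)$, then
$$|v(z)-v(z_0)|\le I(\ell)+m_u(\ma(z)).$$
\end{clm}
\begin{proof}[Proof of claim]
Let $o=z_0-u/8$ and $o'=(o-v(z))/(1+s)\in\BB_{1/2}$. For $\theta\in[0,1]$,
$$z^\theta:=z+t\theta(o-z)=\mb(z)+s\big[(1-\theta)\ma(z)+\theta o'\big].$$
The point in brackets lies in $(1-\theta/2)P$ and on the line $\ma(z)+\R u$. So the points $z^\theta$ outside $D$ have total length at most $s\,m_u(\ma(z))$. Moreover $z^\theta\in D$ for all $\theta\in[1/4,1]$, since $\mb(z)\in B'$.

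The segment $[z^{1/4},z^{1/2}]$ has length at least $t/32$, so it contains a point $z'\in G$. If $z'\in[z_0,z]$, then $z'\in Z$, and we repeat the construction from $z'$. The new segment $[(z')^{1/4},(z')^1]\subset D$ overlaps $[z^{1/4},z^1]$. After finitely many steps we pass $z_0$. Hence $|[z_0,z]\setminus D|\le s\,m_u(\ma(z))$. Now integrate $\nabla v$ along $[z_0,z]$, using $\|\nabla v\|\le1/s$ outside $D$.
\end{proof}

For $z_0\in G_0$ put $w=v(z_0)$, $K=(1+s)P+w$ and
$$F(z_0)=\{z\in G\cap Z:\mb(z)\notin P+w\}.$$
If $z\in G$ and $\mb(z)\in(1+\eta)P$, then $z\in Z$. So by (a), (b) and Proposition \ref{prop:norm},
\begin{equation}\label{eq:BF}
|B\setminus(P+w)|\le|F(z_0)|+C\beta^2.
\end{equation}
The identities
$$z-w=(1+s)\ma(z)+(v(z)-w)=(1+s)(\mb(z)-w)-s(v(z)-w)$$
show that each $z\in F(z_0)$ is within distance $|v(z)-w|$ of both $K$ and its complement, and hence of $\partial K$. Since $\BB(z_0,1/2)\subset K\subset\BB(z_0,4n)$, the points of a ray from $z_0$ within distance $h$ of $\partial K$ have total length at most $Ch$.

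Let $F_u=\{z\in G:m_u(\ma(z))>\beta\}$. As $\int_Pm_u\le C|P\setminus A|\le C\beta^2$, Markov's inequality and (b) give $|F_u|\le C\beta$. For $\ell=z_0+\R u$ we obtain
$$|F(z_0)\cap(z_0+\R_+u)|\le C\Big(I(\ell)+\beta+|\ell\cap F_u|+s^{-1}|\ell\cap(D\setminus G)|\Big).$$
For good lines this follows from Claim \ref{clm:line}, and for the others it is trivial. For fixed $u$, the integral of the right side over $z_0\in\BB_{1/8}$ is at most $C\beta$, by Fubini's theorem, (b) and (c). Integrating over $u$ and using polar coordinates around $z_0$, we find $\int_{G_0}|F(z_0)|\,dz_0\le C\beta$. So $|F(z_0)|\le C\beta$ for some $z_0$, and \eqref{eq:BF} concludes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{prop:OT}}

\begin{proof}
\emph{The set $B'$.} This set is compact. If $y\in B\setminus B'$, then $y+sw\notin D$ for some $w\in(1-\eps)P$. So $B$ misses $y+sw-sA$. Since $\BB(w,\eps)\subset P$, we get
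\begin{equation}\label{eq:low}
|B\cap\BB(y,s\eps)|\le s^n|P\setminus A|.
\end{equation}
Let $y_1,\dots,y_N$ be a maximal $s\eps$-separated subset of $B\setminus B'$, and fix $a_0\in A\cap\BB_{1/2}$. The balls $\BB(y_i+sa_0,s\eps/2)\subset y_i+sP$ have disjoint interiors. Each has measure at most $s^n\eta$ outside $D$, and by \eqref{eq:low} at most $s^n\eta$ inside $B+sa_0$. For $\eta$ small this gives $cNs^n\le|D\setminus(B+sa_0)|\le Cs$. By \eqref{eq:low} and Proposition \ref{prop:A},
$$|B\setminus B'|\le Ns^n|P\setminus A|\le Cs|P\setminus A|\le C\Delta.$$

\emph{The maps.} By the Brenier--McCann theorem \cite{Bre,McC}, there is a convex function $\psi$ whose gradient pushes Lebesgue measure on $B$ to Lebesgue measure on $A$. This gradient is unique, and injective, up to null sets. Replacing $\psi$ by a supremum of tangent planes, we may assume that $\psi$ is finite on $\R^n$ with all subgradients in $P$.

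Each $z$ has a unique representation $z=\mb(z)+s\ma(z)$ with $\ma(z)\in\partial\psi(\mb(z))$. Both $\mb$ and $s\ma$ are $1$-Lipschitz gradients of convex functions \cite{Mor}. Choose a Borel set $B''\subset B'$ of full measure on which $\psi$ is differentiable and $\nabla\psi$ is a measure-preserving injection into $A$. Let $G=\mb^{-1}(B'')$. Then $G\subset D$ and (a) holds.

\emph{Proof of (b) and (c).} Let $t=s/(1+s)$. At almost every point, $(1+s)\nabla\ma$ and $(1+s)\nabla\mb$ are commuting symmetric matrices. Their eigenvalues $\mu_i,\mu_i'\ge0$ satisfy $t\mu_i+(1-t)\mu_i'=1$. The eigenvalues of $\nabla v$ are $1-\mu_i\in[-1/s,1]$, so $v$ is $s^{-1}$-Lipschitz.

The maps $\ma,\mb$ are injective on $G$, and $|\ma(F)|=|\mb(F)|$ for Borel $F\subset G$. By the area formula, $J:=\prod_i\mu_i=\prod_i\mu_i'$ almost everywhere on $G$, and $\int_FJ=(1+s)^n|\ma(F)|$. We use the refined Young inequality of \cite{KM}:
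$$\mu_i^t(\mu_i')^{1-t}\le2t\sqrt{\mu_i\mu_i'}+(1-2t)\mu_i'=1-t\big(\sqrt{\mu_i}-\sqrt{\mu_i'}\big)^2\le1-t(\sqrt{\mu_i}-1)^2.$$
The last step holds because $1$ lies between $\mu_i$ and $\mu_i'$. Taking the product over $i$ gives $J\le1-t\omega^2$, where $\omega=\max_i|\sqrt{\mu_i}-1|$. On the other hand,
$$|D\setminus G|+\int_G(1-J)=|D|-(1+s)^n|B'|\le C\Delta.$$
This proves (b) and shows that $\int_G\omega^2\le C\Delta/s$. We have $\|\nabla v\|\le2\omega+\omega^2$ on $G$, and $\|\nabla v\|\le1/s$ on $D\setminus G$. So (c) follows from the Cauchy--Schwarz inequality.

\emph{Proof of (d).} Suppose that (d) fails at points $z_j$ for a sequence of pairs with $\eta_j\to0$. Normalise $\psi_j(0)=0$. Along a subsequence $P_j\to P$, $s_j\to s\in[0,1]$, $\ma_j(z_j)\to x\in P$, $\mb_j(z_j)\to y$, and $\psi_j\to\psi$ locally uniformly. Then $x\in\partial\psi(y)$, $|x-y|\ge\eps$, and $w:=(y+sx)/(1+s)\in P$.

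The gradients $\nabla\psi_j$ converge almost everywhere, so $\nabla\psi$ preserves Lebesgue measure on $P$. By uniqueness, $\psi=\frac12|\cdot|^2$ on $P$. In particular $w\in\partial\psi(w)$. Monotonicity gives $0\le(x-w)\cdot(y-w)=-s|x-w|^2$. Since $y-w=-s(x-w)$, we get $y=w\in P$. But then
$$0\le\psi(x)-\psi(y)-x\cdot(x-y)=-\tfrac12|x-y|^2,$$
a contradiction.
\end{proof}

\section{Intermediate results for the Linear Theorem (Theorem \ref{thm:linear}): the set $B$}\label{sec:B}

\subsection{Setup}

Let $d=n-1$, and let $\Omega\subset\R^d$ be a regular simplex of circumradius $1/4$ centred at the origin. A \emph{tube} is a rotated copy of $\frac18\Omega\times[\frac12,\infty)$. For a compact set $E$, let $\co_r(E)$ be the union of the convex hulls of the subsets of $E$ of diameter at most $r$. It is compact by Carath\'eodory's theorem.

\subsection{Proposition}

\begin{prop}\label{prop:B}
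There are $s_0,C>0$ such that if $s\le s_0$ and $\Delta<s^nV$, then $|\co(B)\setminus B|\le Cs^{1-n}\Delta$.
\end{prop}

\subsection{Auxiliary Lemmas}

\begin{lem}\label{lem:reg}
For $\eps\in(0,1/4)$ there are $s_0,c,C>0$ with the following property. If $s\le s_0$ and $\Delta<s^nV$, then we can normalise $(A,B)$ and find compact sets $A_1,B_1,B_2,D_1$, with $A\subset A_1\subset P$ and $B\cup B_1\subset B_2$, such that:
\begin{enumerate}[(a)]
\item $(1-\eps)P\subset A_1\cap B_1$, $B_2\subset(1+\eps)P$, and $|B_2\setminus B|\le C\Delta$;
\item $(B_1+sA_1)\cup(B_2+sA)\subset D_1$ and $|D_1|\le(|B_1|^{1/n}+s|A_1|^{1/n})^n+C\Delta$;
\item $|B_1\cap\BB(b,r)|\ge cr^n$ for all $b\in B_2$ and $Cs\le r\le1$.
\end{enumerate}
\end{lem}

\begin{lem}\label{lem:chain}
Let $\tau\in(0,1/2]$ and let $\Omega_0\subset\R^d$ be a simplex. Let $f,g,e,m\colon\Omega_0\to\R$ be Borel functions, with $f$ concave and $e,m\ge0$. Let $W\subset\Omega_0\times\R$ be a compact set containing the graph of $g$, and let $\hat h(z)=\max\{h:(z,h)\in\co(W)\}$. Suppose that for all $(y,h)\in W$ and $x\in\Omega_0$, with $z=(1-\tau)y+\tau x$,
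\begin{equation}\label{eq:point}
(1-\tau)h+\tau f(x)\le(1-\tau)g(z)+\tau f(z)+e(z)+\tau m(x).
\end{equation}
Then $\int_{\Omega_0}(\hat h-g)\le C\big(\tau^{-d}\int_{\Omega_0}e+\int_{\Omega_0}m\big)$, where $C$ depends only on $d$.
\end{lem}

\begin{lem}\label{lem:tube}
In Lemma \ref{lem:reg}, let $\eps$ be small in terms of $n$, and let $s_0$ be small in terms of $\eps$. Then $|\co(B_2\cap T)\setminus B_2|\le Cs^{1-n}\Delta$ for every tube $T$.
\end{lem}

The last lemma plays the role of \cite[Proposition 10.3]{FHT}.

\begin{lem}\label{lem:local}
For $r>0$ there are $\eps,C>0$ with the following property. If $E$ is compact, $\BB_{1/2}\subset E\subset\BB_{2n}$ and $(1-2\eps)\co(E)\subset E$, then $|\co(E)\setminus E|\le C|\co_r(E)\setminus E|$.
\end{lem}

\subsection{Proof of Proposition \ref{prop:B}}

\begin{proof}
Choose $r>0$ and a finite family of tubes, both depending only on $n$, so that each ball $\BB(b,r)$ with $3/4\le|b|\le2n$ lies in one of the tubes. Choose $\eps$ small enough for Lemmas \ref{lem:tube} and \ref{lem:local}, and apply Lemma \ref{lem:reg}. A subset of $B_2$ whose convex hull is not contained in $B_2$ has a point outside $(1-\eps)P\supset\BB_{3/4}$. If its diameter is at most $r$, it therefore lies in one of the tubes. By Lemma \ref{lem:tube}, $|\co_r(B_2)\setminus B_2|\le Cs^{1-n}\Delta$. By Lemma \ref{lem:reg}(a) we may apply Lemma \ref{lem:local} to $B_2$, and so
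$$|\co(B)\setminus B|\le|\co(B_2)\setminus B_2|+|B_2\setminus B|\le Cs^{1-n}\Delta.\qedhere$$
\end{proof}

\subsection{Proofs of Auxiliary Lemmas}

\subsubsection{Proof of Lemma \ref{lem:reg}}

\begin{proof}
Since $\Delta<s^{n-1}\cdot sV$, Proposition \ref{prop:norm} lets us assume that the pair is $\eta$-normalised, with $\eta$ as small as we wish in terms of $\eps$. Apply Proposition \ref{prop:OT} with parameter $\eps'=\eps/16$.

\begin{clm}\label{clm:dens}
There are $c,C$, depending only on $n$, such that $|B\cap\BB(b,r)|\ge cr^n$ for $b\in B$ and $Cs\le r\le1$.
\end{clm}
\begin{proof}[Proof of claim]
Since $\Delta<s^nV$, the hypothesis of Lemma \ref{lem:growth}(b) holds whenever $|B\cap Y|\ge Ms^n$, for a suitable $M=M(n)$. So it suffices to prove this inequality for $Y=\BB(b,6njs)$, with $j=j(n)$ large. Suppose that it fails, and consider the shells $\{y:3nsi<|y-b|\le3ns(i+1)\}$ for $0\le i<2j$.

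Suppose that some shell misses $B$. Apply Lemma \ref{lem:growth}(a) to the parts of $B$ inside and outside it. The inner part contains $b$ and has measure $m<Ms^n$, so
$$m+nsV^{1/n}m^{1-1/n}+s^nV\le\Phi(m)\le\Delta+m+Csm.$$
For small $s$ we have $Csm\le nsV^{1/n}m^{1-1/n}$. Hence $\Delta\ge s^nV$, which is false.

So every shell meets $B$. Let $X$ consist of one point of $B$ from each shell with $i$ even, and let $X'$ be the closure of $B\setminus Y$. Lemma \ref{lem:growth}(a) gives $js^nV=|X+sA|\le s^nV+CMs^n$, which is false for $j$ large.
\end{proof}

If $b\in B\setminus(1+\eps)P$, then $\BB(b,\eps)$ misses $P$, and the claim gives $\eta\ge c\eps^n$. So $B\subset(1+\eps)P$ when $\eta$ is small.

\begin{clm}\label{clm:core}
$|(1-\eps/2)P\setminus D|\le C\Delta$.
\end{clm}
\begin{proof}[Proof of claim]
Let $\rho=s\eps'$. If $z\in G\cap(1-4\eps')P$, then $\ma(z)=(z-v(z))/(1+s)\in(1-3\eps')P$. As $\mb(z)\in B'$, it follows that $\BB(z,\rho)\subset D$. For $0\le k\le N=\lfloor4/s\rfloor$, put
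$$W_k=\big((1-8\eps')P+\BB_{k\rho}\big)\setminus D.$$
For $k<N$ the set $W_k+\BB_\rho$ lies in $(1-4\eps')P$, so it misses $G$. It is therefore contained in $W_{k+1}\cup(D\setminus G)$. Assume $|W_0|>0$, and write $\mu_k=|W_k|^{1/n}$ and $\sigma=|\BB_\rho|^{1/n}$. By the Brunn--Minkowski inequality,
$$(\mu_k+\sigma)^n\le\mu_{k+1}^n+|D\setminus G|.$$
If $|D\setminus G|\le\frac12\sigma\mu_0^{n-1}$, then Lemma \ref{lem:seq} with $L=0$ gives $\mu_N\ge c\eps$. This is impossible for $\eta$ and $s$ small, since $|W_N|\le|P\setminus D|\le\eta+Cs$. Hence $|W_0|\le C(\Delta/s)^{n/(n-1)}\le C\Delta$, where we used $\Delta\le Cs^n$.
\end{proof}

Now define
$$A_1=A\cup(1-\eps)P,\quad B_1=B'\cup(1-\eps)P,\quad B_2=B\cup(1-\eps)P,\quad D_1=D\cup(1-\eps/2)P.$$
The inclusions in (a) and (b) hold for $s\le\eps/2$. By Claim \ref{clm:core}, $|D_1|\le\Phi(V)+C\Delta$. This gives the rest of (b), because $|A_1|\ge V$ and $|B_1|\ge V-C\Delta$. It also gives $|B_2|\le V+C\Delta$, because $\Phi(|B_2|)\le|D_1|$. Property (c) is clear for $b\in(1-\eps)P$. For $b\in B$ it follows from Claim \ref{clm:dens} and $|B\setminus B'|\le Cs^n$.
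\end{proof}

\subsubsection{Proof of Lemma \ref{lem:chain}}

\begin{proof}
Take a finite subset of $W$ that includes a point above each vertex of $\Omega_0$, and let the function $H\le\hat h$ describe the upper boundary of its convex hull. We can make $\int(\hat h-H)$ arbitrarily small. Divide $\Omega_0$ into simplices $S$ on which $H$ is affine, and whose vertices $v_0,\dots,v_d$ satisfy $(v_i,H(v_i))\in W$. Let $u=\hat h-g\ge0$. It suffices to prove for each $S$ that
\begin{equation}\label{eq:S}
\int_Su\le C\mathcal E,\qquad\text{where }\ \mathcal E=\tau^{-d}\int_Se+\int_S(m+\hat h-H).
\end{equation}

Let $\theta_k=(1-\tau)^k$, and let $N$ be the least integer with $\theta_N\le1/(2d+2)$. Then
\begin{equation}\label{eq:theta}
1\ge1-\theta_k=\tau\sum_{j<k}\theta_j\ge\frac{k\tau}{2d+2}\qquad(1\le k\le N).
\end{equation}
For $x=\sum_i\lambda_i(x)v_i\in S$, written in barycentric coordinates, define
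$$z^i_k=\theta_kv_i+(1-\theta_k)x,\qquad\text{so that}\qquad z^i_k=(1-\tau)z^i_{k-1}+\tau x.$$
Apply \eqref{eq:point} first to $(v_i,H(v_i))$, and then successively to the points $(z^i_j,g(z^i_j))$. This gives
$$g(z^i_k)\ge H(v_i)+\frac\tau{1-\tau}\sum_{j=1}^k\big(f(x)-f(z^i_j)\big)-2\sum_{j=1}^ke(z^i_j)-2k\tau m(x).$$
Multiply by $\lambda_i(x)$ and sum over $i$. Since $\sum_i\lambda_i(x)z^i_j=x$, concavity shows that the terms involving $f$ have nonnegative sum, and that $\sum_i\lambda_i(x)\hat h(z^i_k)\le\hat h(x)$. Hence for $1\le k\le N$,
\begin{equation}\label{eq:chain}
\sum_i\lambda_i(x)u(z^i_k)\le2\sum_i\sum_{j=1}^ke(z^i_j)+Cm(x)+(\hat h-H)(x).
\end{equation}

\emph{The case $d\ge2$.} Take $k=N$ and integrate over $x\in S$. By \eqref{eq:theta}, $\int_Se(z^i_j)\,dx\le C(j\tau)^{-d}\int_Se$. As $\sum j^{-d}<\infty$, the right side has integral at most $C\mathcal E$. Every $z\in S$ has $\lambda_i(z)\ge1/(d+1)$ for some $i$, and then $z=z^i_N$ for some $x\in S$ with $\lambda_i(x)\ge1/(2d+2)$. The maps $x\mapsto z^i_N$ are contractions. So the left side has integral at least $\frac1{2d+2}\int_Su$, and \eqref{eq:S} follows.

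\emph{The case $d=1$.} We may assume $v_0=0$ and $v_1=1$. As $x$ ranges over $[1/3,2/3]$, the point $z^0_j$ ranges over $I_j=(1-\theta_j)[1/3,2/3]$. If $z\in I_j$, then $3z/2\le1-\theta_j\le3z$. By \eqref{eq:theta}, this happens for at most $12z/\tau$ indices $j\le N$. Therefore
$$\int_{1/3}^{2/3}\sum_{j=1}^Ne(z^0_j)\,dx=\int_Se(z)\sum_{j\le N:\,z\in I_j}\frac1{1-\theta_j}\,dz\le\frac8\tau\int_Se,$$
and likewise for $z^1_j$. Integrating \eqref{eq:chain} over $[1/3,2/3]$ shows that the mean of $u$ on each $I_k$, $k\le N$, is at most $C\mathcal E$. Taking $k=1$ and integrating over $[0,1/2]$ gives the same bound on $I_0:=[0,\tau/2]$.

Consecutive intervals $I_k$ overlap, and $1/2\in I_N$. So these intervals cover $[0,1/2]$. A minimal subcover has total length at most $2$, whence $\int_0^{1/2}u\le C\mathcal E$. The other half of $S$ is symmetric.
\end{proof}

\subsubsection{Proof of Lemma \ref{lem:tube}}

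\begin{proof}
\emph{Step 1: a common tube.} Assume $T=\frac18\Omega\times[\frac12,\infty)$. Write $U=\Omega\times[0,\infty)$ as an intersection of half-spaces $H_0,\dots,H_n$. Choose translates $H_j'$ of the $H_j$ successively, so that $H_0'\cap\dots\cap H_j'$ contains the same proportion of $B_1$ as $H_0\cap\dots\cap H_j$ does of $A_1$.

Both $A_1$ and $B_1$ contain $\BB_{1/2}$, and $|A_1\triangle B_1|\le C_n\eps$. Each $\partial H_j$ meets the interior of $\BB_{1/2}\cap H_0\cap\dots\cap H_{j-1}$. By induction on $j$, the distance between $\partial H_j'$ and $\partial H_j$ tends to zero with $\eps$, uniformly in the sets. Thus $U':=\bigcap_jH_j'$ equals $\kappa U+w$, with $|\kappa-1|$ and $|w|$ as small as we wish.

The cuts divide $A_1$ and $B_1$ into $n+2$ pairs of pieces of equal proportions. The sums of corresponding cells are separated by hyperplanes. Apply the Brunn--Minkowski inequality to the $n+1$ pairs outside $U$ and $U'$, and use Lemma \ref{lem:reg}(b). This gives
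\begin{equation}\label{eq:cut}
|D_1\cap(U'+sU)|\le\big(|B_1\cap U'|^{1/n}+s|A_1\cap U|^{1/n}\big)^n+C\Delta.
\end{equation}
Put $\tau=s/(\kappa+s)$, $\tilde B_i=(B_i-w)/\kappa$ and $E=(D_1-w)/(\kappa+s)$. Then $\tau$ is comparable to $s$, $\BB_{1/2}\subset\tilde B_1\subset\tilde B_2\subset\BB_{2n}$, and $E$ contains both $(1-\tau)\tilde B_1+\tau A_1$ and $(1-\tau)\tilde B_2+\tau A$. Let
$$W=\tilde B_2\cap\big(\tfrac14\Omega\times[0,\infty)\big).$$
Since $B_2\cap T\subset\kappa W+w\subset B_2$, it suffices to show $|\co(W)\setminus W|\le C\tau^{-d}\Delta$.

\emph{Step 2: fibres.} For $z\in\Omega$ and a set $X$, write $X_z=\{h\ge0:(z,h)\in X\}$. Define
\begin{gather*}
f(z)=\max P_z,\qquad m(z)=|P_z\setminus A_z|,\qquad g(z)=\max(\tilde B_1)_z,\qquad\bar g(z)=|(\tilde B_1)_z|,\\
e(z)=|E_z|-(1-\tau)\bar g(z)-\tau|(A_1)_z|.
\end{gather*}
The function $f$ is concave, with $1/2\le f\le n$. By \eqref{eq:cut}, the convexity of the $n$th power, and Proposition \ref{prop:A},
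\begin{equation}\label{eq:em}
\int_\Omega e\le C\Delta\le C\tau^n,\qquad\int_\Omega m\le C\Delta/\tau.
\end{equation}
Let $\Sigma_z=(1-\tau)(\tilde B_1)_z+\tau(A_1)_z\subset E_z$. The fibres $(\tilde B_1)_z$ and $(A_1)_z$ contain $[0,1/4]$. So $\Sigma_z$ contains $(1-\tau)(\tilde B_1)_z$, a copy of $\tau(A_1)_z$ above it, and a piece of length $\min\{\tau/4,|I|\}$ of each of its gaps $I$. Therefore
\begin{equation}\label{eq:gap}
e(z)\ge|E_z\setminus\Sigma_z|+\min\big\{\tau/4,\ (g(z)-\bar g(z))/2\big\}.
\end{equation}
In particular $e\ge0$. Since $g\le2n$, we also get $\int_\Omega(g-\bar g)\le C\Delta/\tau$.

\emph{Step 3: heights vary slowly.} Let $y,z\in\frac12\Omega$ with $|y-z|\le c\tau$. Then $z=(1-\tau)y+\tau x$ for some $x\in\Omega$. So $E_z\supset(1-\tau)(\tilde B_1)_y$, and $\bar g(y)\le\bar g(z)+C\tau+2e(z)$. By \eqref{eq:em}, every point of $\frac12\Omega$ is within $c\tau/4$ of a point of $\frac12\Omega$ at which $e\le C\tau$. Passing through a sequence of such points, we obtain
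\begin{equation}\label{eq:lip}
\bar g(y)\le\bar g(z)+C(\tau+|y-z|)+2e(z)\qquad\text{for all }y,z\in\tfrac12\Omega.
\end{equation}

Let $(y,h)\in W$ and let $L$ be a large constant. By Lemma \ref{lem:reg}(c), the projection of $\tilde B_1\cap\BB((y,h),L\tau)$ to $\R^d$ has measure at least $c(L\tau)^d$. It lies in $\frac12\Omega$ if $s_0$ is small. By \eqref{eq:em}, $|\{e\ge\tau/4\}|\le C\tau^d$. So the projection contains a point $y'$ with $e(y')<\tau/4$. By \eqref{eq:gap}, $h\le g(y')+L\tau\le\bar g(y')+C\tau$. Together with \eqref{eq:lip} this gives
\begin{equation}\label{eq:top}
h\le g(z)+C\tau+2e(z)\qquad\text{for }z\in\tfrac14\Omega\text{ with }|z-y|\le\tau.
\end{equation}

\emph{Step 4: the pointwise inequality.} Let $(y,h)\in W$, $x\in\frac14\Omega$, $z=(1-\tau)y+\tau x$, and
$$\Gamma=(1-\tau)h+\tau f(x)-(1-\tau)g(z)-\tau f(z).$$
The set $E_z$ contains $(1-\tau)h+\tau A_x$. This is the interval $[(1-\tau)h,(1-\tau)h+\tau f(x)]$ with a set of measure $\tau m(x)$ removed. On the other hand, $\max\Sigma_z\le(1-\tau)g(z)+\tau f(z)$. So \eqref{eq:gap} gives
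$$\min\{\Gamma,\tau/2\}\le e(z)+\tau m(x).$$
By \eqref{eq:top}, $\Gamma\le C\tau+2e(z)$. Whichever term attains the minimum, we conclude that $\Gamma\le C(e(z)+\tau m(x))$.

Lemma \ref{lem:chain} now applies on $\frac14\Omega$, with $Ce$ and $Cm$ in place of $e$ and $m$. By \eqref{eq:em} and Step 2,
$$|\co(W)\setminus W|\le\int_{\Omega/4}(\hat h-g)+\int_{\Omega/4}(g-\bar g)\le C\tau^{-d}\Delta.\qedhere$$
\end{proof}

\subsubsection{Proof of Lemma \ref{lem:local}}

\begin{proof}
Fix a regular simplex $S_0$. An affine map from $S_0$ onto an $E$-simplex is $C$-Lipschitz. So there is $\rho=cr$ such that these maps send sets of diameter at most $4\rho$ to sets of diameter at most $r$. Choose $\alpha$, admissible in Lemma \ref{lem:stop}, with $(2n+2)\alpha|S_0|<\inf_{p\in S_0}|S_0\cap\BB(p,\rho)|$.

\begin{clm}\label{clm:tietze}
There is $c>0$ such that $|\co_{4\rho}(X)\setminus X|\ge c$ for every compact $X\subset S_0$ that contains the vertices of $S_0$ and satisfies $\alpha\le|S_0\setminus X|/|S_0|\le(2n+2)\alpha$.
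\end{clm}
\begin{proof}[Proof of claim]
Otherwise there are such sets $X_j$ with $|\co_{4\rho}(X_j)\setminus X_j|\to0$. Cover $S_0$ by finitely many open balls of radius $\rho$ centred in $S_0$, and let $U_i$ be the concentric open balls of radius $2\rho$. Along a subsequence, the closure of $\co(X_j\cap U_i)$ converges to a compact convex set $K_i$ for each $i$. By the choice of $\alpha$, each $K_i$ has positive volume. Moreover $|(X_j\cap U_i)\triangle K_i|\to0$.

It follows that $K_i\cap U_k$ is contained in $K_k$ up to a null set, and hence entirely. So the compact set $X_\infty=\bigcup_iK_i$ satisfies $X_\infty\cap U_k=K_k\cap U_k$, and is locally convex. If the $i$th and $k$th small balls share a point of $S_0$, then every $X_j$ meets $U_i\cap U_k$, and so $K_i\cap K_k\ne\emptyset$. Thus $X_\infty$ is connected.

By the Tietze--Nakajima theorem \cite{Val}, a closed, connected, locally convex subset of $\R^n$ is convex. As $X_\infty$ contains the vertices of $S_0$, it equals $S_0$. Hence $|S_0\setminus X_j|\to0$, a contradiction.
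\end{proof}

Take $\eps=\alpha/(2n)$. Let $Q'$ be a polytope with vertices in $E$ and with $0$ in its interior. Triangulate its boundary without new vertices, and cone at $0$. Each resulting $E$-simplex $S$ satisfies $(1-2\eps)S\subset E$, so it has vacancy at most $\alpha$. Lemma \ref{lem:stop} covers almost all of $Q'\setminus E$ by simplices $S'$ with disjoint interiors. Claim \ref{clm:tietze} gives $|S'|\le C|S'\cap\co_r(E)\setminus E|$ for each of them. Sum over $S'$, and let $|\co(E)\setminus Q'|\to0$.
\end{proof}

\section{Putting it all together: Proofs of Theorems \ref{thm:main}, \ref{thm:linear} and \ref{thm:light}}\label{sec:end}

Throughout this section $s=t/(1-t)\in[t,2t]$. In the first two proofs the sets are compact, and we let $\Delta$ decrease to $(1+s)^n\delta V$.

\begin{proof}[Proof of Theorem \ref{thm:light}]
There is $c_1>0$ such that Proposition \ref{prop:A} gives the result when $\delta\le c_1t$. If $c_1t<\delta\le c_nt^{n/(n+1)}$, then $t\le(c_n/c_1)^{n+1}$. For $c_n$ small, Proposition \ref{prop:hull} then gives $|P|\le C(\delta/t)^nV$.
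\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:linear}]
Since $\delta/t<t^{n-1}$, there is $t_0=t_0(n)$ such that Propositions \ref{prop:A} and \ref{prop:B} give both bounds for $t\le t_0$. Let $t>t_0$. If $\delta\le c$, apply Proposition \ref{prop:A} to $B+sA$ and to $A+s^{-1}B$, with $\Lambda=1/t_0$. If $\delta>c$, apply Theorem \ref{thm:HK}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\omega=t^{-1/2}\delta^{1/2}+t^{1-n}\delta$ and $V=|A|$. Let $P$ and $Q$ be the closed convex hulls of $A$ and $B$. By Theorems \ref{thm:linear} and \ref{thm:sym}, they are convex bodies, and after a translation
$$|P\setminus A|+|P\triangle Q|\le C\omega V.$$

Suppose first that $\omega\le c$. We argue as in \cite[Proposition 12.1]{FHT}. For a finite set $F\subset P\cup Q$, let $X=(P\cap Q)\cup F$. Then $X+X\subset2P\cup2Q\cup(F+F)$, so $|X+X|\le2^n|X|+2^n|P\triangle Q|$. Proposition \ref{prop:A} with $s=1$ gives $|\co(X)|\le(1+C\omega)V$. Letting $F$ increase to a dense subset of $P\cup Q$, we get $|\co(A\cup B)|\le(1+C\omega)V$.

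Now suppose that $\omega>c$. Since $\omega\le2\sqrt t$, we have $t\ge c$. Also $|P|+|Q|\le CV$. Put $P$ in John's position, so that $c\le V\le C$. The function $z\mapsto|B\cap(z-sA)|$ has integral $s^nV^2\ge c$ and vanishes outside $B+sA$. So $|Q\cap(z-sP)|\ge c$ for some $z$. This convex set has diameter at most $2n$, so it contains a ball of radius $c$. As $Q$ contains this ball and $|Q|\le C$, the diameter of $Q$ is at most $C$. After a translation, $|\co(A\cup B)|\le C\le C\omega V$.
\end{proof}

\section{Open Problems}

Our results do not address the dependence on the dimension. Even for $A=B$ and $t=1/2$, the constant in Theorem \ref{thm:linear} must grow at least exponentially in $n$, and \cite{HSThom} gives the upper bound $e^{O(n\log n)}$ in that case, for small $\delta$. It would be interesting to know whether an exponential constant suffices. For two convex sets, the constant in Theorem \ref{thm:sym} can be taken polynomial in $n$ \cite{FMP09}. We do not know whether this remains true for measurable sets.

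\end{document}
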